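\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem*{conj}{Conjecture}
\newtheorem{rmk}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\F}{\mathcal F}
\newcommand{\ep}{\varepsilon}
\newcommand{\mi}{\mathrm i}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Pf}{Pf}

\title[Stability of sign-changing bubbles]{On the Stability of Sign-Changing Bubbles and a Conjecture of Bahri--Xu}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Bahri and Xu conjectured an inequality for finitely many points in order to control the interaction of sign-changing bubbles by the gradient of the Yamabe functional. We obtain a control of H\"older type without their conjecture and without any nondegeneracy assumption. In $\R^3$ and $\R^4$, every function of bounded energy is a sum of exact solutions and an error, where the error and all the interactions are bounded by a power of the gradient. In $\R^3$ this power cannot in general exceed $1/2$. We also prove that the Albouy--Moeckel Pfaffians are positive, which gives a complete proof of the Bahri--Xu conjecture on the line.
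\end{abstract}
\maketitle

\section{Introduction}
Let $n\in\{3,4\}$ and $q=2n/(n-2)$. By stereographic projection, the Yamabe equation on $\mathbb S^n$ becomes
\begin{equation}\label{eq}
\Delta u+u^{q-1}=0,\qquad u\in\dot H^1(\R^n),
\end{equation}
where $q-1$ is $5$ or $3$. We write $\|u\|=\|\nabla u\|_{L^2}$ and
\[
I(u)=\frac12\|u\|^2-\frac1q\int_{\R^n}u^q,\qquad \Gamma(u)=\|I'(u)\|=\|\Delta u+u^{q-1}\|_{\dot H^{-1}}.
\]
The positive solutions of \eqref{eq} are the translates and dilates of one explicit function $W$. There are also many sign-changing solutions \cite{Ding,DMPP}. They have not been classified, and they are not known to be nondegenerate in general.

By a theorem of Struwe \cite{St}, a bounded sequence with $\Gamma(u_\nu)\to0$ splits, along a subsequence, into rescaled solutions called bubbles. For Morse theory one needs more, namely a lower bound for $\Gamma$ in terms of the interactions of the bubbles. When signs are allowed, these interactions may cancel. Bahri and Xu \cite{BX} (see also \cite{Ba}) established their Morse lemma at infinity on $\mathbb S^3$ under additional hypotheses, one of which is the case $m=3$ of the following statement.

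\begin{conj}[Bahri--Xu]
For distinct $x_1,\dots,x_p\in\R^m$, let $A$ be the matrix with zero diagonal and entries $|x_i-x_j|^{-1}$. There is $c(p,m)>0$ such that for all $V=(v_1,\dots,v_p)^{\mathrm T}\in\R^p$,
\[
|AV|^2+\sup_i\Big|V^{\mathrm T}\frac{\partial A}{\partial x_i}V\Big|\ge c(p,m)\sum_{i\ne j}\frac{v_j^2}{|x_i-x_j|^2}.
\]
\end{conj}

Xu \cite{Xu} proved the case $p=3$. Chen, Ge, Jia and Lu \cite[Theorem 1.1]{CGJL} showed that, for a given $m$, the conjecture holds for all $p$ if and only if the system
\begin{equation}\label{null}
\sum_{j\ne i}\frac{v_j}{|x_i-x_j|}=0,\qquad v_i\sum_{j\neq i}\frac{x_i-x_j}{|x_i-x_j|^3}v_j=0,\qquad 1\le i\le p,
\end{equation}
never has a non-zero solution for $p\ge2$. They then treated the cases $m=1$ and $p=4,5$.

We do not settle the conjecture in $\R^3$. Our main purpose is to show that the interactions can be controlled by the gradient without it, for any number of bubbles with arbitrary profiles, positions and scales.

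\begin{thm}\label{thm:A}
Let $n\in\{3,4\}$ and $E\ge0$. There are $C,\theta>0$ with the following property. For every $u\in\dot H^1(\R^n)$ with $\|u\|^2\le E$, there are solutions $U_1,\dots,U_p$ of \eqref{eq}, with $0\le p\le C$ and $\|U_i\|\le C$, such that
\begin{equation}\label{main}
\Big\|u-\sum_{i=1}^pU_i\Big\|+\sum_{i\ne j}\|U_iU_j\|_{L^{q/2}}\le C\,\Gamma(u)^\theta .
\end{equation}
\end{thm}

\begin{rmk}
Since $\int\nabla U_i\cdot\nabla U_j=\int U_i^{q-1}U_j$, it follows that $|I(u)-\sum I(U_i)|\le C\Gamma(u)^\theta$ as well. If a cluster of bubbles happens to be an exact solution, it may be counted as a single $U_i$. This cannot be avoided, as one sees by taking $u$ to be that solution.
\end{rmk}

Theorem \ref{thm:A} is a quantitative form of Struwe's theorem. For positive bubbles, sharp results of this kind are due to Ciraolo, Figalli and Maggi \cite{CFM}, Figalli and Glaudo \cite{FG}, and Deng, Sun and Wei \cite{DSW}; see Jin, Xiong and Zhou \cite{JXZ} for bounded domains. These works use the explicit form and the nondegeneracy of $W$. Near one fixed solution, analyticity can replace nondegeneracy, by the method of Simon \cite{Si}; Aryan \cite{Ar} uses analyticity in this way for \eqref{eq}. That method does not apply when bubbles separate. For conformally invariant problems on surfaces, inequalities near special bubble trees were obtained in \cite{MRS,Ru}.

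For positive bubbles in dimensions $3$ and $4$, the distance and the integrals $\int U_i^{q-1}U_j$ are bounded linearly by $\Gamma(u)$ \cite{FG}. With signs, the kernel of the matrix $A$ forces a loss in the exponent.

\begin{thm}\label{thm:B}
If $n=3$ and $E>4\|W\|^2$, then Theorem \ref{thm:A} fails for every $\theta>1/2$.
\end{thm}

Our last result concerns the conjecture itself. The argument for $m=1$ in the arXiv version of \cite{CGJL}, on which the cases $p=4,5$ rest, has a gap (see Remark \ref{gap}). We close it by a different method.

\begin{thm}\label{thm:C}
Let $t>0$, let $p$ be even, and let $x_1<\dots<x_p$ be real. The antisymmetric matrix with entries $(x_j-x_i)^{-t}$ for $i<j$ has positive Pfaffian. Consequently, the Bahri--Xu conjecture holds for $m=1$ and any number of points.
\end{thm}

The non-vanishing of these Pfaffians is a conjecture going back to Albouy and Moeckel \cite{AM}, in the inverse problem for collinear central configurations. The best earlier result we know is that of Ferrario \cite{Fe}, which covers $p\le6$, and $p\le10$ when $t=2$.

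In Section \ref{sec:2} we prove a \L ojasiewicz inequality for a class of functions of finitely many variables, some of which tend to infinity. In Section \ref{sec:3} we reduce Theorem \ref{thm:A} to that inequality; the large variables are the lengths of the necks of a bubble tree. In Section \ref{sec:4} we prove Theorems \ref{thm:B} and \ref{thm:C}.

\section{A finite-dimensional inequality}\label{sec:2}
For $T_0,\kappa>0$ let
\[
\Omega=\{T\in\C:\ \re T>T_0,\ |\im T|<e^{\kappa\re T}\}.
\]

\begin{defn}
Let $B$ be a ball in a complex Banach space. A holomorphic function on $\Omega^k\times B$ has \emph{degree at most $m$} if, for each $j$ and with the other variables fixed, its restriction to every progression $(T_j+2\pi\mi\mathbb Z)\cap\Omega$ is a polynomial of degree at most $m$. A function $F$ is \emph{admissible} if $F=\sum_{m\ge0}F_m$, where $F_m$ has degree at most $m$ and $|F_m|\le C\vartheta^m$ for some $\vartheta<1$. It is \emph{real} if every $F_m$ is real at real points.
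\end{defn}

\begin{thm}\label{thm:fin}
Let $k\ge0$, let $B$ be a ball about $0$ in $\C^d$, and let $h$ be a finite tuple of real admissible functions on $\Omega^k\times B$. Let $L_\nu\to\infty$, and let $(T_\nu,z_\nu)$ be real points with
\[
z_\nu\to0,\qquad T_{j,\nu}\to\infty,\qquad T_{j,\nu}=o(L_\nu),\qquad |h(T_\nu,z_\nu)|\le Ce^{-L_\nu}.
\]
Then there is $\ep>0$ such that, for infinitely many $\nu$, $h$ has a real zero within distance $e^{-\ep L_\nu}$ of $(T_\nu,z_\nu)$.
\end{thm}

Admissible functions have expansions in $T^le^{-aT}$ which may diverge, so the classical inequality does not apply. We shall move the sequence slightly so that the value of $h$ lies in a field which has no non-zero element as small as $e^{-\ep L}$.

The principle that such an expansion determines the function comes from Ilyashenko's work on limit cycles \cite{Il}; see also \cite{KRS}. Adjoining one element at a time follows \cite{DMM}, estimates of Gevrey type are used in \cite{DS}, and our domains resemble the complex cells of \cite{BN}. Expansions on nested complex domains also appear in the recent preprint \cite{OA}. We use no result of these papers.

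\subsection{Expansions}
\begin{lem}\label{lem:exp}
Let $F$ be admissible and scalar, and let $\emptyset\ne J\subset\{1,\dots,k\}$. There are constants $K,C$ and admissible functions $F_{al}$ on $\Omega^{k-|J|}\times B$, indexed by $a,l\in\mathbb N_0^J$ with $l_j\le Ka_j$ and real if $F$ is, with the following property. Suppose that $\re T_j\ge C$ and $(2|T_j|)^K\le e^{\re T_j/4}$ for $j\in J$, and put $\rho=\max_{j\in J}|e^{-T_j}|$. Then
\[
\Big|F-\sum_{a\in\mathcal I}\sum_lF_{al}\,T_J^l\,e^{-a\cdot T_J}\Big|\le C\rho^{N/3}
\]
whenever $N\ge1$ and $\{|a|<N\}\subset\mathcal I\subset\{|a|\le\rho^{-1/(9K)}\}$.
\end{lem}

\begin{proof}
First let $g$ be a function on $\Omega$ of degree at most $m$ with $|g|\le1$. Put $M=(m+2)^K$, and for $0<|x|\le1/M$ put $H=|x|^{-\kappa}$. If the integer $K\ge2/\kappa$ is large, independently of $m$, then
\[
H^{1/2}\ge100(m+1)^2,\qquad T_0<\log(1/|x|)\le H^{1/2}.
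\]
The solutions $T\in\Omega$ of $e^{-T}=x$ are spaced by $2\pi$ on a vertical segment of half-length $H$ centred at $\log(1/|x|)$. On them $g$ agrees with a polynomial $G(T)=\sum_{l\le m}G_l(x)T^l$, and $G_l$ is holomorphic by Lagrange interpolation. On the segment, Markov's inequality gives $\max|G'|\le(m^2/H)\max|G|$. Hence $\max|G|\le2$ and $\max|G^{(l)}|\le2(m^2/H)^l$. Taylor's formula at the centre gives $|G(T)|\le3$ for $|T|\le H^{1/2}$, so $|G_l(x)|\le3|x|^{\kappa l/2}$. Thus $G_l$ is holomorphic at $0$ and vanishes there to order at least $l/K$. Therefore, for $|e^{-T}|<1/M$,
\[
g(T)=\sum_{a\ge0}\sum_{l\le Ka}g_{al}T^le^{-aT},\qquad |g_{al}|\le3M^a .
\]
The linear maps $g\mapsto g_{al}$ preserve holomorphy and degrees in any further variables. They preserve reality, since the expansion is unique.

Apply this to $F_m$ in each variable $T_j$, $j\in J$. The coefficients satisfy $|F_{m,al}|\le C\vartheta^m(m+2)^{K|a|}$, so $F_{al}=\sum_mF_{m,al}$ is admissible. Our assumptions give $\sum_l|T_J^le^{-a\cdot T_J}|\le\rho^{3|a|/4}$. If $(m+2)^K\le\rho^{-1/4}$, the series of $F_m$ converges, and its terms outside $\mathcal I$ contribute at most $C\vartheta^m\sum_{|a|\ge N}\rho^{|a|/2}\le C\vartheta^m\rho^{N/3}$. For the other $m$ we have $|a|\le\sqrt{m+2}$ on $\mathcal I$, so $F_m$ and its truncated series are both at most $C\vartheta^{m/2}$. These $m$ contribute at most $C\exp(-c\rho^{-1/(4K)})$. This is at most $C\rho^N$, because $N\le\rho^{-1/(9K)}+1$.
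\end{proof}

\subsection{Frames}
Fix a nonprincipal ultrafilter on $\mathbb N$; ``almost all $\nu$'' refers to it. Real sequences, identified when they agree for almost all $\nu$, form an ordered field $\R^*$. Every bounded element has a real limit. We write $x\ll y$ if $x/y$ has limit $0$, and $x\asymp y$ if $x/y$ and $y/x$ are bounded. We call $x$ \emph{small} if $x\ll1$.

Let $b\in(\R^*)^s$. Let $\mathcal D$ be a filter base of connected open sets $D\subset\C^s$, called \emph{domains}, such that $D\cap\R^s$ is connected and contains almost all $b_\nu$. Write $\D_r^d$ for the polydisc of radius $r$ about $0$. A \emph{germ} is a holomorphic function $f(t,z)$ on some $D\times\D_r^d$ which is real at real points, taken up to shrinking $D$ and $r$. It \emph{converges} to $f^\circ\in\R\{z\}$ if, for some $r$, $\sup_{D\times\D^d_r}|f-f^\circ|\to0$ as $D$ shrinks.

\begin{defn}
A \emph{frame} consists of $b$, $\mathcal D$ and rings $R_d$ of germs, $d\ge0$, with the following properties. Here $\Bbbk=R_0$, and $A_d$ is the set of convergent elements of $R_d$.
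\begin{enumerate}
\item[(F1)] $\Bbbk$ is a field, and $\omega\in\Bbbk$ converges whenever $\omega(b)$ is bounded. If $\omega(b)>0$, then $\log\omega$ is a germ and $\omega^\alpha\in\Bbbk$ for all $\alpha\in\mathbb Q$.
\item[(F2)] $R_d$ contains $\Bbbk$ and $\R\{z\}$. Every non-zero $f\in R_d$ equals $\omega g$ with $\omega\in\Bbbk$, $g\in A_d$ and $g^\circ\ne0$.
\item[(F3)] If $f\in R_d$ and $g\in(A_{d'})^d$ with $g^\circ(0)=0$, then $f(t,g(t,z'))\in R_{d'}$. The rings are also stable under every real linear map $\C\{z\}\to\C\{z'\}$ which sends each $H^\infty(\D_r^d)$ boundedly to some $H^\infty(\D^{d'}_{r'})$.
\item[(F4)] If $f(t,y,z)\in A_{1+d}$, $f^\circ(0)=0$ and $\partial_yf^\circ(0)\ne0$, then $f(t,g,z)=0$ for some $g\in A_d$ with $g^\circ(0)=0$.
\end{enumerate}
\end{defn}

The trivial frame $\F_0$ has $s=0$ and $R_d=\R\{z\}$. We usually omit $t$, and we identify $\Bbbk$ with a subfield of $\R^*$ by evaluation at $b$. A frame \emph{extends} another if its base point and its domains lie over the old ones, every old domain has a new one over it, and the old rings pull back into the new ones.

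\begin{lem}\label{lem:adj}
Let $\F$ be a frame and $y\in\R^*\setminus\Bbbk$. Then $\F$ has an extension, with one more coordinate and with field $\Bbbk'\ni y$, such that:
\begin{enumerate}
\item every non-zero element of $\Bbbk'$ is $\asymp\omega|y-y_0|^\alpha$ for some $\omega,y_0\in\Bbbk$ and $\alpha\in\mathbb Q$;
\item every new domain $D'$ lies over an old domain $D$, and through each real point of $D'$ passes a holomorphic section $D\to D'$ which is real at real points.
\end{enumerate}
\end{lem}

\begin{proof}
In each of two cases we define the new rings and show that every non-zero element has the form
\begin{equation}\label{nf}
\mathfrak m\,g(\mathbf Y,z),\qquad g\in A_{j+d},\quad g^\circ(0,z)\not\equiv0,
\end{equation}
where $\mathfrak m$ is a monomial and $\mathbf Y$ is a $j$-tuple of germs converging to $0$, as specified below.

\emph{Case 1. For some $y_0\in\Bbbk$, the element $Y=|y-y_0|$ is not $\asymp$ any element of $\Bbbk$.} The new coordinate is $\lambda$, with base value $\log Y$, and we regard $Y$ as the function $e^\lambda$. The domains are
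\[
\{(t,\lambda):t\in D,\ |\omega_1(t)|<|e^\lambda|<|\omega_2(t)|\},
\]
where $\omega_1\ll Y\ll\omega_2$ are positive elements of $\Bbbk$, and one of the two bounds may be absent. Here $D$ is so small that $\log\omega_1,\log\omega_2$ are defined and $|\omega_1|<|\omega_2|$ on it. By (F1) these sets form a filter base. The sections in (2) are $\lambda=(1-\eta)\log\omega_1+\eta\log\omega_2$, or $\lambda=\log\omega_i+\eta$ if there is one bound, with $\eta$ a real constant.

A \emph{monomial} is $\omega Y^\alpha$ with $0\neq\omega\in\Bbbk$ and $\alpha\in\mathbb Q$. Since $\Bbbk$ contains rational powers, small monomials converge to $0$, and monomials with different $\alpha$ are never $\asymp$. The new rings consist of all $\mathfrak m f(\mathbf Y,z)$, where $\mathfrak m$ is a monomial, $\mathbf Y$ is a tuple of small monomials, and $f\in R_{j+d}$.

Given $\mathbf Y$, there are small monomials $P=\omega Y^{1/l}$ and $Q=\omega'Y^{-1/l}$ such that each entry of $\mathbf Y$ outside $\Bbbk$ is a bounded element of $\Bbbk$ times a positive integral power of $P$ or $Q$. (One of them may not be needed.) So it suffices to consider $f(P,Q,z)$. Separate the terms $P^iQ^j$ with $i\ge j$ from those with $i<j$, and use that $PQ$ is a small element of $\Bbbk$. By (F3) we get $f_1(P,z)+f_2(Q,z)$ with $f_1,f_2\in R_{1+d}$ and $f_2(0,z)=0$.

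If $f_1\ne0$, write $f_1=\omega g$ as in (F2), let $N$ be the order of $g^\circ$ in $P$, and expand $g=\sum_{i<N}g_i(z)P^i+P^N\tilde g(P,z)$. Then $\tilde g^\circ(0,z)\not\equiv0$. Apply (F2) to the non-zero $g_i$, and treat $f_2$ in the same way. We obtain a finite sum of terms \eqref{nf} whose monomials have distinct exponents. Factoring out the largest monomial gives \eqref{nf}.

\emph{Case 2. For every $y_0\in\Bbbk$, $y-y_0$ is $\asymp$ an element of $\Bbbk$.} The new coordinate is $y$. Call $Y=(y-y_0)/\omega$, with $y_0,\omega\in\Bbbk$, a \emph{chart} if its base value is small. Charts exist. Of any two charts, one is an affine function of the other with bounded slope and small constant term. Hence the sets $\{t\in D,\ |Y|<1\}$ form a filter base, every chart converges to $0$, and the germs $f(Y,z)$ with $f\in R_{1+d}$ form rings. The sections are $Y=\text{const}$. The monomials are now the non-zero elements of $\Bbbk$, and $\mathbf Y$ is one chart.

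Let $f\ne0$. By (F2) we may assume that $f$ converges, with $f^\circ=Y^Nh(Y,z)$ and $h(0,z)\not\equiv0$. If $N=0$ we have \eqref{nf}. Otherwise we lower $N$ as follows. Choose $\beta$ with $\partial_z^\beta h(0,0)\ne0$. By (F4) there is a small $y_1\in\Bbbk$ with $\partial_Y^{N-1}\partial_z^\beta f(y_1,0)=0$. By hypothesis $Y=y_1+\omega(1+Y')$ for a chart $Y'$ and a small non-zero $\omega\in\Bbbk$. Taylor's formula at $y_1$ gives
\[
f=\sum_{i<N}f_i(z)\,\omega^i(1+Y')^i+\omega^N(1+Y')^N\big(h(0,z)+o(1)\big),\qquad f_i\in R_d .
\]
By (F2), each non-zero $f_i\omega^i$ is an element of $\Bbbk$ times a germ with non-zero limit. Divide $f$ by the largest in absolute value among these elements and $\omega^N$. The quotient converges to a non-zero polynomial $\sum_{i\le N}p_i(z)(1+Y')^i$, where $p_N$ is a real multiple of $h(0,z)$ and $\partial^\beta p_{N-1}(0)=0$. If $Y'^N$ divided this polynomial, we would have $p_N\ne0$ and $p_{N-1}=-Np_N$, a contradiction. So the order has decreased, and \eqref{nf} follows by induction.

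In both cases \eqref{nf} gives (F1), (F2) and assertion (1). If \eqref{nf} converges, then $\mathfrak m$ is bounded, so it is small or lies in $\Bbbk$. Thus the convergent elements are the $g(\mathbf Y,z)$ with $g\in A_{j+d}$. Properties (F3) and (F4) now follow from those of $\F$, with $\mathbf Y$ treated as additional variables.
\end{proof}

\subsection{Adjoining exponentials}
Let $1\ll S_1\ll\dots\ll S_r$ be positive elements of $\R^*$. We construct successive extensions $\F_0,\F_1',\F_1,\dots,\F_r',\F_r$ and elements $\psi_i$ of the field of $\F_i'$, with $\psi_i-S_i$ small. The field of $\F_i$ will contain $e^{-\alpha\psi_i}$ for all real $\alpha$, and each of its non-zero elements will satisfy
\begin{equation}\label{size}
\big|\log|\omega(b)|\big|\le C_\omega(1+S_i).
\end{equation}
We put $S_0=\psi_0=0$.

Suppose that $\F_{i-1}$ is constructed. If its field contains an element $\psi_i$ with $\psi_i-S_i$ small, put $\F_i'=\F_{i-1}$. Otherwise obtain $\F_i'$ by adjoining $\psi_i=S_i$ with Lemma \ref{lem:adj}. For $i=1$ we are in Case 1 with $y_0=0$, so $\psi_1=e^\lambda$ and the domains of $\F_1'$ are right half-planes. Denote the rings of $\F_i'$ by $R_d',A_d',\Bbbk'$. By \eqref{size} and Lemma \ref{lem:adj}(1), for each $\omega\in\Bbbk'$ the element $\omega(e^{-\psi_{i-1}}/\psi_i)^N$ is small for some $N$. So are $\psi_{i-1}/\psi_i$ and $1/\psi_i$. By (F1), all three converge to $0$.

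Take any domain $D$ of $\F'_i$ on which $\log\psi_i$ is defined, $\re\log\psi_i>1$ and $|\psi_i|\ge|\psi_{i-1}|$. Keep the component of
\begin{equation}\label{cut}
\{t\in D:\ |\im\log\psi_i(t)|<1/2\}
\end{equation}
which contains the real points. These components are the domains of $\F_i$, and the base point is unchanged. Put $X=e^{-\psi_i}$. On these domains $\re\psi_i\ge|\psi_i|/2$. Hence $X$ converges to $0$, and for all $\omega\in\Bbbk'$ and $\ep>0$,
\begin{equation}\label{G}
|\omega|\le|X|^{-\ep}\quad\text{on some domain.}
\end{equation}

\begin{lem}\label{lem:uniq}
Let $f$ be holomorphic on a domain $D$ of $\F_i$. If $|f|\le\exp(-|X|^{-c})$ for some $c>0$, then $f=0$.
\end{lem}

\begin{proof}
Let $t^0$ be a real point of $D$, with first coordinate $\sigma_0$. The domain $D$ is obtained from a half-plane by the fibrations of Lemma \ref{lem:adj} and by $i$ cuts \eqref{cut}. Composing the sections through $t^0$ gives a curve $\gamma:[\sigma_0,\infty)\to D\cap\R^s$ with $\gamma(\sigma_0)=t^0$. Put $\ell_j=\log\psi_j\circ\gamma$, so that $1<\sigma=\ell_1(\sigma)\le\dots\le\ell_i(\sigma)$.

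Before the first cut, the curve is holomorphic on discs of a fixed radius about all $\sigma\ge\sigma_0$. A fibration does not affect these discs. Before the $j$-th cut, $\re\ell_j>0$ on the disc about $\sigma$. If we divide its radius by $10\ell_j(\sigma)$, the Schwarz lemma gives $|\ell_j-\ell_j(\sigma)|\le1/4$, so the smaller disc survives the cut. In the end $\gamma$ maps the disc of radius $c_0\ell_i(\sigma)^{-i}$ about $\sigma$ holomorphically into $D$, and $\re\psi_i\circ\gamma\ge e^{\ell_i(\sigma)}/2$ there.

Choose $\sigma_1$ such that $\ell=\ell_i(\sigma_1)=\max_{[\sigma_0,\sigma_1]}\ell_i$. Then $\sigma_1\le\ell$, and $\ell$ can be taken arbitrarily large. Put $\varrho=c_0\ell^{-i}$. We have $|f\circ\gamma|\le1$ on the $\varrho$-neighbourhood of $[\sigma_0,\sigma_1]$. By the three circles theorem, a bound $\eta$ on a disc of radius $\varrho/4$ centred on this interval gives the bound $\eta^{1/2}$ on the concentric disc of radius $\varrho/2$. We pass from $\sigma_1$ to $\sigma_0$ in at most $C\ell^{i+1}$ such steps, and obtain
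\[
|f(t^0)|\le\exp\big(-2^{-C\ell^{i+1}}\exp(ce^\ell/2)\big).
\]
Let $\ell\to\infty$. Then $f$ vanishes at all real points of $D$, and hence on $D$.
\end{proof}

The ring $R_d$ of $\F_i$ consists of the germs $f$ for which there is a formal series $\hat f=\sum_{\alpha\in\Lambda}f_\alpha X^\alpha$ with the following properties.
\begin{itemize}
\item $\Lambda\subset\R$ and $\sum_{\alpha\in\Lambda}e^{-M\alpha}<\infty$ for some $M>0$.
\item $f$ and all $f_\alpha$ are holomorphic on one set $D\times\D_r^d$, and the germ of each $f_\alpha$ comes from $R_d'$.
\item For some $c,N_0>0$, on this set,
\begin{equation}\label{gev}
\Big|f-\sum_{\alpha<N}f_\alpha X^\alpha\Big|\le|X|^{cN}\quad\text{for all real $N$ with } N_0\le N\le|X|^{-c}.
\end{equation}
\end{itemize}

\begin{lem}\label{lem:frame}
$\F_i$ is a frame extending $\F_i'$, and it satisfies \eqref{size}.
\end{lem}

\begin{proof}
We freely shrink $D,r,c$ and enlarge $N_0$. The class is stable under sums and under the linear maps of (F3). By \eqref{G} it is stable under multiplication by $\omega X^\alpha$, for $\omega\in\Bbbk'$ and $\alpha\in\R$.

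If all the germs $f_\alpha$ are zero, the $f_\alpha$ vanish on the connected set $D\times\D_r^d$. Then \eqref{gev} with $N=|X|^{-c}$ and Lemma \ref{lem:uniq} give $f=0$. Otherwise we apply (F2) to the first non-zero coefficient and get
\begin{equation}\label{lead}
f=\omega X^{\alpha_0}g,\qquad \hat g=g_0+\sum_{\alpha>0}g_\alpha X^\alpha,\qquad \omega\in\Bbbk',\quad g_0\in A_d',\quad g_0^\circ\ne0 .
\end{equation}

Call $f$ \emph{regular} if $\hat f=f_0+\sum_{\alpha>0}f_\alpha X^\alpha$ with $f_0\in A_d'$. For finitely many regular germs we may use one semigroup $\Lambda\subset[0,\infty)$, since $\sum_{\alpha>0}e^{-M\alpha}<1$ for large $M$. Use \eqref{gev} for the exponents $\alpha\ge N_0$, and (F2) and \eqref{G} for the finitely many others. We get, for $0<\alpha<N$ and $1\le N\le|X|^{-c}$,
\begin{equation}\label{reg}
|f_\alpha X^\alpha|\le2|X|^{c\alpha},\qquad \Big|f-\sum_{\alpha<N}f_\alpha X^\alpha\Big|\le C|X|^{cN}.
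\end{equation}
In particular $f$ converges to $f_0^\circ$. By \eqref{lead} and \eqref{G}, every convergent element is regular.

We next show that products, substitutions and implicit functions of regular germs are regular. Their formal series are given by Taylor's formula. For an implicit function, $g_0$ comes from (F4) in $\F_i'$, and the other coefficients are found recursively by dividing by $\partial_yf_0(g_0,z)$. All these coefficients are holomorphic on one common set and come from the rings of $\F_i'$. It remains to check \eqref{gev}.

Fix $t$ and $1\le N\le|X(t)|^{-c}$, and put $\rho=|X(t)|^{c/2}$. Consider pairs $(\sum_{\alpha\in\Lambda,\,\alpha<N}a_\alpha\xi^\alpha,\ v)$ with $a_\alpha,v\in\C$ and $\xi$ an indeterminate. Multiply them componentwise, discarding the powers $\xi^\alpha$ with $\alpha\ge N$. Since $\rho\le1$, they form a commutative Banach algebra with the norm
\[
\sum|a_\alpha|\rho^{-\alpha}+\rho^{-N}\Big|v-\sum a_\alpha\Big| .
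\]
A regular $f$ defines a holomorphic map $\mathbf f(z)=(\sum_{\alpha<N}f_\alpha X^\alpha\xi^\alpha,f)$ into this algebra. By \eqref{reg}, $\|\mathbf f-f^\circ\mathbf 1\|\to0$ as $D$ shrinks, uniformly in $t,N,z$. Therefore the product $\mathbf{fg}$ and the Taylor series $\mathbf f(\mathbf g)$ are uniformly bounded. In the situation of (F4), the map $\mathbf y\mapsto\mathbf y-\mathbf f(\mathbf y,z)/\partial_yf^\circ(0)$ is a contraction of a fixed small ball when $z$ is small, so its fixed point is uniformly bounded too. In each case the two components of the result are the truncated formal series and the actual function. A uniform bound on the norm gives \eqref{gev}, with a smaller $c$.

Together with \eqref{lead} and \eqref{G}, this proves that the $R_d$ are rings satisfying (F1)--(F4) and \eqref{size}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fin}]
Regard $T_j,z,L$ as having values in $\R^*$. If $x\asymp y$, then $x-cy\ll y$ for some real $c$. By Gaussian elimination, the real span of the $T_j$ therefore has a basis no two elements of which are $\asymp$. Let $S_1\ll\dots\ll S_r$ be its unbounded elements, taken positive. Then $S_r\ll L$. Construct the frames above. There are real numbers $c_{ji},c_j$ such that
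\[
\mathbf T_j(t,\zeta)=\sum_ic_{ji}\psi_i(t)+c_j+\zeta_j
\]
takes the value $T_j$ at $t=b$ and a small $\zeta$. The \emph{level} of $j$ is the largest $i$ with $c_{ji}\ne0$; this coefficient is positive.

We claim that if a real admissible $F$ involves only variables $T_j$ of level at most $i$, then $F(\mathbf T,z)$ belongs to the ring of $\F_i$, as a germ in $(t,\zeta,z)$. For $i=0$ this is clear. Let $J$ be the set of variables of level $i$; we may assume $J\ne\emptyset$. On a small domain, all the $\mathbf T_j$ involved are large and satisfy $|\arg\mathbf T_j|<1$. So Lemma \ref{lem:exp} applies, with $|X|^C\le\rho\le|X|^{1/C}$. For $j\in J$, the germs $\mathbf T_j$ and $e^{-\mathbf T_j}X^{-c_{ji}}$ come from $\F_i'$. By induction, so do all the $F_{al}(\mathbf T,z)$, and they are holomorphic on one common set. Collect the terms with the same value of $\sum_Ja_jc_{ji}$, and take $\mathcal I=\{a:\sum_Ja_jc_{ji}<N\}$. This gives \eqref{gev} and proves the claim.

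Call a frame \emph{moderate} if $\log|\omega(b)|\ll L$ for all non-zero $\omega$ in its field. By \eqref{size}, $\F_r$ is moderate. Consider in turn the entries $y\in\R^*$ of the small vector $(\zeta,z)$. If the current field contains an element $y'$ with $|y-y'|\le e^{-\ep L}$ for some real $\ep>0$, choose it. Otherwise put $y'=y$ and adjoin it. By Lemma \ref{lem:adj}(1), the frame stays moderate.

We end with a moderate frame and a small vector $(\zeta',z')$ over its field, within $e^{-\ep L}$ of $(\zeta,z)$ for some $0<\ep\le1$. By the claim and (F3), the components of $h(\mathbf T(b,\zeta'),z')$ belong to this field. By Cauchy's estimates they are at most $Ce^{-\ep L}$. Since the frame is moderate, they are zero.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:3}
\subsection{The energy of a neck}
Let $S=\mathbb S^{n-1}$, $\mu_0=(n-2)/2$ and $\mathsf D=(-\Delta_S+\mu_0^2)^{1/2}$. The eigenvalues of $\mathsf D$ are $\mu=\mu_0,\mu_0+1,\dots$, so $2\mu$ is a positive integer. On an annulus $\varrho_0\le|x|\le\varrho_0e^{2T}$, $T\ge2$, put $v(s,\omega)=\varrho^{\mu_0}u(\varrho\omega)$ with $\varrho=\varrho_0e^s$. Let $\mathbf a=(a_0,a_1)\in H^{1/2}(S)^2$ be the traces of $v$ at $s=0$ and $s=2T$, and let
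\[
\|v\|_T^2=\int_0^{2T}\!\!\int_Sv_s^2+(\mathsf Dv)^2,\qquad I_T(v)=\frac12\|v\|_T^2-\frac1q\int_0^{2T}\!\!\int_S v^q .
\]
On the annulus we have
\begin{equation}\label{cyl}
\int|\nabla u|^2=\|v\|_T^2+\mu_0\big(\|a_0\|_{L^2}^2-\|a_1\|_{L^2}^2\big),\qquad\int u^q=\int v^q,
\end{equation}
and \eqref{eq} becomes $v_{ss}-\mathsf D^2v+v^{q-1}=0$. The trace inequality near the outer sphere gives $\|v\|_T\le C(\|\nabla u\|_{L^2}+\|u\|_{L^q})$, with norms taken on the annulus.

The Sobolev, trace and extension inequalities on the cylinder are uniform in $T$. So there is $\eta>0$ such that $I_T$ is uniformly convex on the ball $\|v\|_T\le\eta$. If $v,\tilde v$ lie in this ball and $\tilde v$ is a solution, then
\begin{equation}\label{conv}
\|v-\tilde v\|_T\le C\big(\|\mathbf a-\tilde{\mathbf a}\|_{H^{1/2}}+\|I_T'(v)\|_{H^{-1}}\big).
\end{equation}
For small $\mathbf a$, the contraction principle gives a solution with traces $\mathbf a$ and norm at most $C\|\mathbf a\|$. We call it the \emph{small solution} and denote its energy $I_T$ by $N(T,\mathbf a)$. It minimizes $I_T$ among the functions in the ball with these traces. Hence $N$ is convex in $\mathbf a$.

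\begin{prop}\label{prop:neck}
Take $T_0=2$ and $\kappa=1/4$. There are a ball $B$ about $0$ in the complexification of $H^{1/2}(S)^2$ and functions $N_m$ on $\Omega\times B$, real at real points and of degree at most $m$, such that $|N_m|\le C4^{-m}$ and $N=\sum N_m$ at real points. Moreover, the small solution satisfies
\begin{equation}\label{decay}
\|v\|_{H^1(\{|s-T|\le1\})}\le Ce^{-T/4}.
\end{equation}
\end{prop}

\begin{proof}
Let $T\in\Omega$ and $R=\re T$. Join $0$ to $2T$ by the path $\gamma(s)$, $0\le s\le2R$, with $\re\gamma(s)=s$, whose imaginary part is linear on $[R-1,R+1]$ and constant on either side. Put $\chi(s)=\exp(\frac14\min(s,2R-s))$. Since $|\im T|<e^{R/4}$, we have $|\gamma'|\le C\chi$.

Let $\beta=\frac12+\frac1q$. Then $H^\beta(S)\subset L^q(S)$ and $L^{q/(q-1)}(S)\subset H^{-\beta}(S)$. We use the norm $\|v\|_*=\|\chi v\|_{L^q(0,2R;H^\beta)}$. Put
\[
v_0(t)=\frac{\sinh((2T-t)\mathsf D)\,a_0+\sinh(t\mathsf D)\,a_1}{\sinh(2T\mathsf D)},\qquad
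G(t,t')=\frac{\sinh(t\mathsf D)\sinh((2T-t')\mathsf D)}{\mathsf D\sinh(2T\mathsf D)},
\]
where $t$ precedes $t'$ on the path, and extend $G$ symmetrically. For $\epsilon\in\C$ consider
\begin{equation}\label{fix}
v(s)=v_0(\gamma(s))+\epsilon\int_0^{2R}G(\gamma(s),\gamma(s'))\,v(s')^{q-1}\gamma'(s')\,ds' .
\end{equation}
On the eigenspace of $\mu$, the multipliers in $\chi v_0$ are at most $Ce^{-\mu s/2}$ and $Ce^{-\mu(2R-s)/2}$. Their $L^q$ norms are at most $C\mu^{-1/q}$, so Minkowski's inequality gives $\|v_0\circ\gamma\|_*\le C\|\mathbf a\|$. The multiplier of $G$ is at most $C\mu^{-1}e^{-\mu|s-s'|}$. Therefore
\[
\frac{\chi(s)}{\chi(s')}\|G\|_{H^{-\beta}\to H^\beta}\le C\sup_\mu\mu^{2/q}e^{-\mu|s-s'|/2}\le C|s-s'|^{-2/q}.
\]
Convolution with $|s|^{-2/q}$ maps $L^{q/(q-1)}(\R)$ to $L^q(\R)$, and $\chi|\gamma'|\le C\chi^{q-1}$. So the integral in \eqref{fix} is a $(q-1)$-linear map which is bounded for $\|\cdot\|_*$, uniformly in $T\in\Omega$.

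For small $\mathbf a$ and $|\epsilon|<5$, the contraction principle now gives a solution of \eqref{fix}, holomorphic in $(\epsilon,\mathbf a)$, with $\|v\|_*\le C\|\mathbf a\|$. Define
\begin{align*}
N^\epsilon(T,\mathbf a)={}&\frac12\sum_\mu\mu\int_S\frac{\cosh(2\mu T)(a_{0,\mu}^2+a_{1,\mu}^2)-2a_{0,\mu}a_{1,\mu}}{\sinh(2\mu T)}\\
&+\epsilon\int_0^{2R}\!\!\int_S\Big(\frac12v^{q-1}(v-v_0\circ\gamma)-\frac1qv^q\Big)\gamma'\,ds ,
\end{align*}
where $a_{i,\mu}$ are the spectral components of $a_i$. This function is uniformly bounded, so $N^\epsilon=\sum\epsilon^mN_m$ with $|N_m|\le C4^{-m}$. For real data and $\epsilon=1$, $v$ is the small solution and $N^1=N$. The bound on $\|v\|_*$ and Caccioppoli's inequality give \eqref{decay}.

It remains to study the dependence on $T$. Suppose first that $a_0,a_1$ are finite sums of spherical harmonics. By induction from \eqref{fix}, the coefficient of $\epsilon^m$ in $v$ is a finite sum of terms
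\[
t^iT^je^{\lambda t}\phi(T)Y(\omega),\qquad t=\gamma(s),\quad i+j\le m,\quad 2\lambda\in\mathbb Z,
\]
where $Y$ is a spherical harmonic and $\phi$ is holomorphic and $2\pi\mi$-periodic on $\re T>0$. Indeed, each integration raises $i+j$ by at most one. One more integration shows that $N_m$ is holomorphic in $T$ and has degree at most $m$. Both properties pass to bounded pointwise limits, so they hold for all $\mathbf a\in B$.
\end{proof}

\subsection{The bubble tree}
By the Sobolev inequality there is $e_0>0$ with $\|U\|^2\ge e_0$ for every non-zero solution. We argue by induction, assuming the theorem for $E-e_0/2$; this is vacuous if $E<e_0/2$.

Suppose that the theorem fails for $E$. Choose $u_\nu$ for which it fails with $C=\nu$ and $\theta=1/\nu$. Put $\tau=\tau_\nu=\Gamma(u_\nu)$. The choice $p=0$ shows that $\tau\to0$, and the choice $U_1=u_\nu$ shows that $\tau>0$ for large $\nu$. Put $L=\log(1/\tau)$. To reach a contradiction, it suffices to prove the conclusion with fixed $C,\theta$ along a subsequence. We pass to subsequences freely and often omit $\nu$.

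Struwe's theorem \cite{St} (see \cite{Ge} for the profile decomposition in $\R^n$) gives finitely many non-zero solutions $W_j$, centres $x_j$ and scales $r_j$ such that
\[
\Big\|u_\nu-\sum_jr_j^{-\mu_0}W_j\Big(\frac{\cdot-x_j}{r_j}\Big)\Big\|\to0,\qquad \frac{r_i}{r_j}+\frac{r_j}{r_i}+\frac{|x_i-x_j|^2}{r_ir_j}\to\infty\quad(i\ne j).
\]
If there is no bubble, then $u_\nu\to0$ and $\|u_\nu\|\le2\tau$, and we are done.

Otherwise consider the sequences of balls $B(x_j,r_j)$ and $B(x_i,r_i+r_j+|x_i-x_j|)$. We may assume that the ratios of the radii, and of the distances between centres to the radii, converge in $[0,\infty]$. Write $B\preceq B'$ if $B$ lies in a fixed concentric dilate of $B'$. Keep one ball from each equivalence class, choosing the ball of a bubble if there is one, and denote these balls again by $B(x_i,r_i)$. Any two of them have a least upper bound among them, and those above a given one are totally ordered. So they are the vertices of a rooted tree. If $j$ is a child of $i$, then $r_j/r_i\to0$ and $(x_j-x_i)/r_i$ has a limit $\xi_j$. Different children of $i$ have different limits, and a vertex which is not a bubble has at least two children. By invariance we assume that the root is $B(0,1)$.

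For a small $\delta>0$ let
\[
P_i=\{|x|<1/\delta\}\setminus\bigcup_{j\text{ child of }i}\{|x-\xi_j|\le\delta\},
\]
where the condition $|x|<1/\delta$ is omitted at the root. Let $\mathcal H$ be the Hilbert space of tuples $w=(w_i)$ with $w_i\in L^q(P_i)$ and $\nabla w_i\in L^2(P_i)$, with squared norm $\sum_i\int_{P_i}|\nabla w_i|^2+(1+|x|^2)^{-2}w_i^2$.

Let $k$ be the number of edges. For $j$ a child of $i$ we introduce parameters $T_j\in\R$ and $\zeta_j\in\R^n$ by
\begin{equation}\label{par}
r_j=\delta^2e^{-2T_j}r_i,\qquad x_j=x_i+r_i(\xi_j+\zeta_j).
\end{equation}
Along our sequence $T_j\to\infty$ and $\zeta_j\to0$. Conversely, any large $T$ and small $\zeta$ define centres and scales by \eqref{par}. Put $\Theta_{i,\zeta}(x)=x+\sum_j\chi_j(x)\zeta_j$, summed over the children of $i$. Here the $\chi_j$ are smooth, have disjoint compact supports in $\{|x|<1/\delta\}$, and equal $1$ near $\{|x-\xi_j|\le\delta\}$. Then $\R^n$ is divided into the \emph{thick parts} $x_i+r_i\Theta_{i,\zeta}(P_i)$ and the \emph{necks}
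\[
\{r_j/\delta\le|x-x_j|\le\delta r_i\},
\]
which are cylinders of length $2T_j$. The \emph{thick data} of a function $u$ are $w_i=r_i^{\mu_0}u(x_i+r_i\Theta_{i,\zeta}(\cdot))$. The traces of $u$ on the $j$-th cylinder are $\mathbf a_j(w)$, where $\mathbf a_j$ is a bounded linear map independent of $(T,\zeta)$.

In the coordinates $(x-x_i)/r_i$, each bubble is fixed, or concentrates at $\xi_j$ for the child $j$ of $i$ above it, or has energy tending to zero on bounded sets. The last case does not occur at the root. It follows that the thick data $w_\nu$ of $u_\nu$ converge in $\mathcal H$ to some $w^0$. It also follows that $\limsup_\nu\int(|\nabla u_\nu|^2+u_\nu^q)$, taken over the necks, tends to $0$ as $\delta\to0$. We fix $\delta$ so that this quantity is smaller than all the dimensional constants required below.

For $w$ near $w^0$, let $u[T,\zeta,w]\in\dot H^1$ be the function with thick data $w$ which is the small solution on each neck. By \eqref{cyl} and \eqref{conv},
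\begin{equation}\label{lip}
\big\|u[T,\zeta,w]-u[T,\zeta,\tilde w]\big\|\le C\|w-\tilde w\|,\qquad \big\|u_\nu-u[T_\nu,\zeta_\nu,w_\nu]\big\|\le C\tau .
\end{equation}
Moreover,
\[
\Phi(T,\zeta,w):=I(u[T,\zeta,w])=\mathcal E(\zeta,w)+\sum_jN(T_j,\mathbf a_j(w)).
\]
Here $\mathcal E$ consists of the energies of the thick parts, pulled back to the $P_i$, and the boundary terms in \eqref{cyl}. It is a polynomial in $w$ whose coefficients are holomorphic in $\zeta$ near $0$. Its Hessian in $w$ at $(0,w^0)$ is the identity plus a compact operator.

Since $u[T,\zeta,w]$ solves the equation on the necks, $I'(u[T,\zeta,w])\varphi$ equals $\partial_w\Phi$ applied to the thick data of $\varphi$. The map from $\varphi\in\dot H^1$ to its thick data is bounded and has a bounded right inverse, uniformly in $(T,\zeta)$. Hence
\begin{equation}\label{grad}
C^{-1}\Gamma(u[T,\zeta,w])\le\|\nabla_w\Phi(T,\zeta,w)\|\le C\,\Gamma(u[T,\zeta,w]).
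\end{equation}
Along a subsequence, one of the following two cases occurs.

\subsection{Case 1. $T_j\ge\ep L$ for some $j$ and some $0<\ep\le1$}
Multiply $u[T_\nu,\zeta_\nu,w_\nu]$ by a cutoff which vanishes on the part $|s-T_j|\le1/2$ of the $j$-th neck and equals $1$ outside the part $|s-T_j|\le1$. The result is $u^1+u^2$, where the supports of $u^1$ and $u^2$ are separated by an annulus of fixed modulus. By \eqref{decay} and \eqref{lip},
\[
\|u_\nu-u^1-u^2\|\le C\tau^{\ep/4}.
\]
The function $\Gamma$ is Lipschitz on bounded sets, and multiplication by a cutoff adapted to the annulus is uniformly bounded on $\dot H^1$. Hence $\Gamma(u^1)+\Gamma(u^2)\le C\tau^{\ep/4}$.

Each side carries a bubble. On the inner side there is a leaf at or below $j$. On the outer side there is either the parent of $j$ or a leaf at or below another of its children. Therefore $\|u^1\|^2,\|u^2\|^2\le E-e_0/2$ for large $\nu$, and the induction hypothesis applies to $u^1$ and $u^2$.

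We take the union of the two resulting families of solutions. If $U_i$ belongs to the family of $u^1$, then, summing over that family,
\[
U_i^2\le|U_i|\,\Big|\sum_lU_l-u^1\Big|+\sum_{l\ne i}|U_iU_l|\qquad\text{on }\{u^1=0\}.
\]
Thus $\|U_i\|_{L^q(\{u^1=0\})}\le C\tau^\theta$ for some $\theta>0$, and likewise for $u^2$. The sets $\{u^1=0\}$ and $\{u^2=0\}$ cover $\R^n$. By H\"older's inequality, the interactions between the two families are at most $C\tau^\theta$. This proves \eqref{main} along the subsequence.

\subsection{Case 2. $T_j=o(L)$ for all $j$}
We shall find one solution close to $u_\nu$.

The function $N^\epsilon$ is admissible, with $\mathbf a$ and $|\epsilon|<3$ as parameters. Apply Lemma \ref{lem:exp} with $\mathcal I=\{0\}$. After decreasing $\kappa$, we find that $N^\epsilon(T,\mathbf a)$ converges uniformly to a holomorphic function $N^\epsilon(\infty,\mathbf a)$ as $\re T\to\infty$ in $\Omega$. Put
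\[
\Phi_\infty=\mathcal E+\sum_jN^1(\infty,\mathbf a_j),\qquad
\Phi^\epsilon=\Phi_\infty+\sum_j\big(N^\epsilon(T_j,\mathbf a_j)-N^\epsilon(\infty,\mathbf a_j)\big).
\]
Then $\Phi^1=\Phi$, and the coefficient of $\epsilon^m$ in $\Phi^\epsilon$ has degree at most $m$. As $T_0\to\infty$, $\Phi^\epsilon\to\Phi_\infty$ uniformly for $T\in\Omega^k$, $|\epsilon|<3$ and $(\zeta,w)$ in a complex neighbourhood of $(0,w^0)$.

By \eqref{lip} and \eqref{grad}, $\|\nabla_w\Phi(T_\nu,\zeta_\nu,w_\nu)\|\le C\tau$. Hence $\nabla_w\Phi_\infty(0,w^0)=0$. Since $N^1(\infty,\cdot)$ is convex, the Hessian of $\Phi_\infty$ in $w$ at this point is a coercive operator plus a compact one. So its kernel $\mathcal K$ is finite-dimensional, and it is invertible on $\mathcal K^\perp$. Let $\Pi$ be the orthogonal projection onto $\mathcal K$, and write $z=(\zeta,y)$ with $y\in\mathcal K$. For $T_0$ large and $z$ in a small complex ball, the contraction principle solves
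\begin{equation}\label{LS}
(1-\Pi)\nabla_w\Phi^\epsilon(T,\zeta,w^0+y+\phi)=0
\end{equation}
by a unique small $\phi=\phi^\epsilon(T,z)$ in the complexification of $\mathcal K^\perp$. It is bounded and holomorphic in $(\epsilon,T,z)$, and real at real points. Put
\[
w^\epsilon(T,z)=w^0+y+\phi^\epsilon(T,z),\qquad h^\epsilon(T,z)=\Pi\nabla_w\Phi^\epsilon(T,\zeta,w^\epsilon(T,z)).
\]

We claim that $h^1$ is admissible. Write $\phi^\epsilon=\sum\epsilon^m\phi_m$ and fix a progression in one variable $T_j$. For $\epsilon=0$, equation \eqref{LS} is the same at all points of the progression. So $\phi_0$, and the linearization of \eqref{LS} at $\phi_0$, are constant along it. For $m\geq1$, the coefficient of $\epsilon^m$ in \eqref{LS} expresses $\phi_m$ as a sum of multilinear terms in $\phi_{m_1},\dots,\phi_{m_l}$. Here $1\le m_i<m$, and the coefficients of such a term have degree at most $m-m_1-\dots-m_l$. By induction $\phi_m$ has degree at most $m$. The same is then true of the coefficient of $\epsilon^m$ in $h^\epsilon$, which is at most $C2^{-m}$ by Cauchy's estimates. This proves the claim.

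Let $z_\nu=(\zeta_\nu,\Pi(w_\nu-w^0))$. The contraction estimate gives
\[
\|w_\nu-w^1(T_\nu,z_\nu)\|+|h^1(T_\nu,z_\nu)|\le C\tau .
\]
By Theorem \ref{thm:fin}, along a subsequence there are real zeros $(T',z')$ of $h^1$ within $\tau^\ep$ of $(T_\nu,z_\nu)$, where $0<\ep\le1$. Put $w'=w^1(T',z')$, so that $\|w'-w_\nu\|\le C\tau^\ep$. By \eqref{grad},
\[
U=u[T',\zeta',w']
\]
is an exact solution of \eqref{eq}.

It remains to compare the two decompositions of $\R^n$. Let $x_i',r_i'$ be the centres and scales defined by $(T',\zeta')$. By \eqref{par} and the hypothesis of this case,
\begin{equation}\label{shift}
\Big|\frac{r_i}{r_i'}-1\Big|+\frac{|x_i-x_i'|}{r_i'}\le Ce^{2\sum T_j}\tau^\ep\le\tau^{\ep/2}.
\end{equation}
We use the standard small-energy regularity \cite{BK}: a solution whose $L^q$ norm on the unit ball is below a dimensional constant is bounded in $C^2$ on the half ball by a multiple of that norm. Since $w'\to w^0$ and $U$ is small in $L^q$ on the necks, the functions $(r_i')^{\mu_0}U(x_i'+r_i'\,\cdot)$ are locally bounded in $C^2$ on a fixed neighbourhood of $\overline P_i$, uniformly in $\nu$.

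Let $w''$ be the thick data of $U$ for the parameters $(T_\nu,\zeta_\nu)$. At the root, $w''$ and $w'$ agree outside a fixed compact set. So \eqref{shift} and the $C^2$ bounds give $\|w''-w'\|\le C\tau^{\ep/2}$. The two systems of necks differ by thin layers on which the energy of $U$ tends to zero. Hence $U$ is also the small solution on the necks of $(T_\nu,\zeta_\nu)$, that is, $U=u[T_\nu,\zeta_\nu,w'']$. Now \eqref{lip} gives
\[
\|u_\nu-U\|\le C\tau^{\ep/2},
\]
which is \eqref{main} with $p=1$. This completes the proof of Theorem \ref{thm:A}.\qed

\section{Further results on the interaction matrix}\label{sec:4}
\subsection{The exponent}
\begin{proof}[Proof of Theorem \ref{thm:B}]
Here $W=(1+|x|^2/3)^{-1/2}$. Take
\[
x_{1,2}=(\pm\tfrac12,0,0),\qquad x_{3,4}=(0,\pm\tfrac12,\sqrt{7/2}),\qquad V=(1,1,-1,-1)^{\mathrm T}.
\]
Then $|x_1-x_2|=|x_3-x_4|=1$ and the other distances equal $2$, so $AV=0$. For $r\to0$ let $W_i=v_ir^{-1/2}W((\cdot-x_i)/r)$ and $u=\sum W_i$. Let $d$ be the distance to the four points. Since $AV=0$, we have $|\sum_{j\ne i}W_j|\le Cr^{1/2}(r+d)$ near $x_i$. Hence $|u^5-\sum W_i^5|\le Cr^{5/2}(r+d)^{-3}$ on $\R^3$. Taking the $L^{6/5}$ norm gives $\Gamma(u)\le Cr^2$.

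Suppose that \eqref{main} holds with $\theta>1/2$. Its left side is then $o(r)$. Pass to a sequence along which $p$ is constant and the $U_j$, rescaled by $r$ about each $x_i$, converge weakly. For a fixed $i$, the limits are smooth solutions with sum $v_iW$ and with pairwise products zero. As $W$ has no zeros and $\R^3$ is connected, exactly one of them is non-zero. This partitions $\{1,2,3,4\}$ into sets $J_j$, some possibly empty. Since $\sum\|U_j\|^2\to4\|W\|^2$, we get $\|U_j-\sum_{i\in J_j}W_i\|\to0$.

Fix a large $R$. On $\{d\ge Rr\}$, $U_j$ is small in $L^6$, and $d^{1/2}|U_j|$ is uniformly small by small-energy regularity. So $-\Delta-U_j^4$ obeys the maximum principle there and has the supersolution $\sum_i|x-x_i|^{-9/10}$. Thus $|U_j|\le Cr^{2/5}d^{-9/10}$ on this set. It follows that $r^{-1/2}U_j^5$ converges to $4\pi\sqrt3\sum_{i\in J_j}v_i\delta_{x_i}$, and that
\[
r^{-1/2}U_j\to\sqrt3\sum_{i\in J_j}\frac{v_i}{|x-x_i|}\quad\text{in $C^1_{\rm loc}$ away from the four points.}
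\]
On a small fixed sphere about $x_i$, with unit normal $\mathbf n$, the equation gives
\[
\int\big(\tfrac12|\nabla U_j|^2-\tfrac16U_j^6\big)\mathbf n-(\partial_{\mathbf n}U_j)\nabla U_j=0 .
\]
Dividing by $r$ and passing to the limit, we find
\[
\sum_{l\in J_j\setminus\{i\}}v_l\frac{x_i-x_l}{|x_i-x_l|^3}=0\qquad\text{for } i\in J_j.
\]
If $J_j$ contains both signs, the third component of this sum is not zero. If $J_j$ is $\{1,2\}$ or $\{3,4\}$, the sum has a single term. Hence each $J_j$ has at most one element. But then two of the $U_j$ satisfy $|U_jU_l|\ge cr$ on a fixed ball, a contradiction.
\end{proof}

\subsection{The case $m=1$}
We write the Pfaffian as a boundary correlation of a quantum Ising chain, using the Jordan--Wigner transformation \cite{LSM}. The Pfaffian form of boundary Ising correlations is classical \cite{GBK}, and a similar reduction to a chain was used for the sign problem of impurity models in \cite{Yoo}.

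\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $\Pf(f)$ be the Pfaffian with entries $f(x_j-x_i)$ for $i<j$. We first show that $\Pf(f)\ge0$ if $f(r)=\int e^{-\lambda r}d\sigma(\lambda)$ for a positive measure $\sigma$ on $(0,\infty)$. By approximation and scaling, we may assume that $\sigma$ is a probability measure with $N$ atoms. Its symmetrization about $0$ is the spectral measure, at the first basis vector, of an invertible $2N\times2N$ Jacobi matrix with zero diagonal and off-diagonal entries $b_l>0$. A diagonal unitary conjugation turns this matrix into the Hermitian matrix $M$ with $M_{l,l+1}=\mi b_l=-M_{l+1,l}$, and does not change the spectral measure.

Let $X_j,Y_j,Z_j$ be the Pauli matrices acting on the $j$-th factor of $(\C^2)^{\otimes N}$. Put $\gamma_{2j-1}=Z_1\cdots Z_{j-1}X_j$ and $\gamma_{2j}=Z_1\cdots Z_{j-1}Y_j$. These matrices are Hermitian, and $\gamma_l\gamma_{l'}+\gamma_{l'}\gamma_l=2\delta_{ll'}$. Let
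\[
H=c+\frac\mi2\sum_lb_l\gamma_l\gamma_{l+1}=c-\frac12\sum_jb_{2j-1}Z_j-\frac12\sum_jb_{2j}X_jX_{j+1},
\]
with $c$ chosen so that the least eigenvalue is $0$. The off-diagonal entries of $-H$ are nonnegative, so $e^{-rH}$ has nonnegative entries for $r\geq0$. By the Perron--Frobenius theorem there is a unit vector $\Psi\in\ker H$ with nonnegative entries.

For $\gamma(\xi)=\sum\xi_l\gamma_l$ we have $[H,\gamma(\xi)]=\gamma(M\xi)$. Let $P_\pm$ be the positive and negative spectral projections of $M$. Then $\gamma(P_-\xi)\Psi=0$ and $\gamma(P_+\xi)^*\Psi=0$. Consequently
\[
\langle\Psi,\gamma_1e^{-rH}\gamma_1\Psi\rangle=2(e^{-rM}P_+)_{11}=f(r),
\]
and Wick's formula, applied to the operators $e^{-x_iH}\gamma_1e^{x_iH}$, gives
\[
\Pf(f)=\big\langle\Psi,\gamma_1e^{-(x_2-x_1)H}\gamma_1\cdots e^{-(x_p-x_{p-1})H}\gamma_1\Psi\big\rangle .
\]
Since $\gamma_1=X_1$ also has nonnegative entries, $\Pf(f)\ge0$.

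Now take $f(r)=r^{-t}$. For $a>0$ and $|\ep|\le1$, the function $f+\ep f(\cdot+a)$ is a positive multiple of the Laplace transform of $(1+\ep e^{-a\lambda})\lambda^{t-1}\ge0$. If $\Pf(f)=0$, the derivative of its Pfaffian at $\ep=0$ must therefore vanish:
\[
\sum_{i<j}(-1)^{i+j+1}\Pf_{ij}(f)\,(x_j-x_i+a)^{-t}=0\qquad\text{for all }a>0.
\]
Here $\Pf_{ij}$ omits $x_i$ and $x_j$. The functions $a\mapsto(r+a)^{-t}$ with distinct $r$ are linearly independent, and the distance $x_p-x_1$ occurs only once. So $\Pf_{1p}(f)=0$. This is impossible by induction on $p$, the empty Pfaffian being $1$. Hence $\Pf(f)>0$.

Finally, suppose that \eqref{null} has a non-zero solution with $m=1$ and $p\ge2$. By the first equations, at least two $v_i$ are non-zero. Discard the points with $v_i=0$, and let $B$ be the antisymmetric matrix with entries $(x_j-x_i)/|x_j-x_i|^3$ on the remaining points. Then $BV=0$. For $V'=(x_jv_j)_j$ we have $(BV')_i=x_i(BV)_i+(AV)_i=0$. Thus $\dim\ker B\ge2$. But by the case $t=2$, every principal submatrix of $B$ of even size is invertible, so $\dim\ker B\le1$. This contradiction and \cite[Theorem 1.1]{CGJL} prove the conjecture for $m=1$.
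\end{proof}

\begin{rmk}\label{gap}
In the proof for $m=1$ in \cite{CGJL}, the relation $\sum_k\operatorname{sgn}(k-s)w_k=0$ is obtained by taking the real inner product of
\[
\sum_{k\neq s}\operatorname{sgn}(k-s)\frac{y_k-y_s}{|y_k-y_s|^2}w_k=0
\]
with $y_s$, where $y_k=e^{\mi\alpha_k}$. This would be valid for real $w_k$, but there $w_k=e^{-\mi\alpha_k/2}v_k$. The displayed sum equals $\mi e^{\mi\alpha_s/2}\sum_{k\ne s}v_k/|y_k-y_s|$, so its vanishing only restates $AV=0$.
\end{rmk}

\end{document}
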